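\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\af}{\mathfrak a}
\newcommand{\cf}{\mathfrak c}
\newcommand{\ef}{\mathfrak e}
\newcommand{\mf}{\mathfrak m}
\newcommand{\nf}{\mathfrak n}
\newcommand{\bd}[1]{\boldsymbol{#1}}
\newcommand{\pq}{\preccurlyeq}
\newcommand{\sq}{\succcurlyeq}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\artanh}{artanh}
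\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\avg}{avg}

\title{Mass in shrinking balls and the sup-norm problem for $\GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Hecke--Maa\ss{} newform $f$ of level $N=p^{4n}$ and large eigenvalue $\lambda$ satisfies $\|f\|_\infty\ll_p(N\lambda)^{33/160+\eps}\|f\|_2$. This lowers the exponent $5/24$ of Iwaniec--Sarnak and Assing--Toma in the spectral and the depth aspect at once. When only one of $N$ and $\lambda$ grows, we reach the exponent $13/64$. The proof bounds the mass of $f$ in a very small ball, using an amplifier of Rankin--Selberg length and cancellation on the geometric side of the pretrace formula.
\end{abstract}

\section{Introduction}

Values of arithmetic eigenfunctions are usually bounded by amplification. One inserts a short combination of Hecke operators into the pretrace formula and estimates the geometric side in absolute value. For $\GL(2)$ this leads to the exponent $5/24$, both at the real place and at a prime where the level is deep.

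Here we use an amplifier so long that it isolates a single representation. The price is that the geometric side must now be shown to cancel. This becomes possible once the value of the form at a point is replaced by its mass in a small ball.

Section~\ref{sec:sketch} outlines the argument. Sections~\ref{sec:local}--\ref{sec:padic} are local and put the real and $p$-adic kernels into a common shape. Section~\ref{sec:amp} reduces our theorems to a mean square estimate, which is proved in Sections~\ref{sec:ms1} and~\ref{sec:ms2}.

\subsection{The main theorem}

The $L^2$-norm on $\Gamma_0(N)\backslash\mathbb H$ is taken with respect to the invariant probability measure.

\begin{theorem}\label{th:1}
Let $p$ be an odd prime, $n\ge0$ and $N=p^{4n}$. Let $f$ be a cuspidal Hecke--Maa\ss{} newform for $\Gamma_0(N)$ with trivial nebentypus and sufficiently large Laplace eigenvalue $\lambda$. Then
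\[
\|f\|_\infty\ll_{p,\eps}(N\lambda)^{\frac{33}{160}+\eps}\|f\|_2 .
\]
\end{theorem}

\begin{theorem}\label{th:2}
Under the same hypotheses,
\[
\|f\|_\infty\ll_{N,\eps}\lambda^{\frac{13}{64}+\eps}\|f\|_2,
\qquad\text{and}\qquad
\|f\|_\infty\ll_{p,\lambda_1,\eps}N^{\frac{13}{64}+\eps}\|f\|_2\quad\text{if }\lambda\le\lambda_1 .
\]
\end{theorem}

We have $\frac{33}{160}=\frac5{24}-\frac1{480}$ and $\frac{13}{64}=\frac5{24}-\frac1{192}$. In terms of the spectral parameter $T$, the bound $T^{5/12+\eps}$ for $\mathrm{SL}_2(\Z)$ becomes $T^{13/32+\eps}$.

These results are unconditional, but far from the conjectured truth. They also fall short of the exponent $3/16$ that amplification gives under an unproved lower bound for Hecke eigenvalues. We have not been able to prove the exponent $13/64$ uniformly in both parameters.

\subsection{A short history of the problem}

The local bound for square $N$ is $(N\lambda)^{1/4}$. Earlier improvements relevant to us are the following.
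\begin{itemize}
\item \textbf{The spectral aspect.} Iwaniec and Sarnak \cite{IS} proved $\lambda^{5/24+\eps}$. Templier \cite{Te} and Saha \cite{Sa} made this uniform in the level.
\item \textbf{The depth aspect.} Hu and Saha \cite{HS} proved $N^{5/24+\eps}$ on compact quotients. Assing and Toma \cite{AT} obtained $(N\lambda)^{5/24+\eps}$ under the hypotheses of Theorem~\ref{th:1}. We use their description of localised vectors and their bound in the cusp.
\end{itemize}

Several of our ingredients have precedents. The passage from mass in small balls to sup-norms appears in \cite{HR,So}; see \cite{Yo} for the arithmetic setting. Mean squares of Hecke kernels, and the splitting of a matrix into its trace and traceless part, are central to the fourth moment method of Khayutin, Nelson and Steiner \cite{KS,KNS,St} and to Nelson's work on quantum variance \cite{Ne}. For spectral fourth moments at Heegner points see \cite{AH}. Rankin--Selberg theory was used in place of a theta kernel in \cite{BHMM}. Finally, Jung \cite{Ju} bounded quantum variance in spectral windows of length $T^{1/3}$. Windows of length $T^{1/5}$ were reached by Khan and Young \cite{KY} for Eisenstein observables, and more recently in \cite{X}. Our observables shrink at a rate faster than $T^{-1/2}$, and we treat them by a different method.

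\section{Sketch of the proof}\label{sec:sketch}

This section is informal and is not used later. Take $N=1$, $\|f\|_2=1$ and $z$ in a compact set.

If $B$ is the mean of $|f|^2$ over the ball of radius $1/(T\theta)$ about $z$, then $|f(z)|^2\ll B/\theta$. The Rankin--Selberg sum $\sum_{m\le TH}\lambda_f(m)\lambda_{f'}(m)$, together with its dual, detects $f'=f$ among the forms with spectral parameter within $H$ of $T$. The pretrace formula and Cauchy--Schwarz then give
\[
B^2\ll\sum_{m\le TH}|\Kc(m)|^2,\qquad \Kc(m)=(H/T)^{1/2}\sum_{\det\gamma=m}e^{iT\,d(\gamma z,z)} .
\]
Write $\gamma=t+x$ with $x$ traceless. Then $t$ has size $L=(TH)^{1/2}$, and $x$ lies in a disc of radius $L/H$ and thickness $L\theta$. Absolute values recover only the local bound.

We open the square and fix $a=t_1-t_2$. The equation $\det\gamma_1=\det\gamma_2$ then makes $t_1$ a linear function of $\det x_1-\det x_2$. Because the disc is thin, the phase separates in $x_1$ and $x_2$ when $t_1$ runs over a short window. A second application of Cauchy--Schwarz leaves pairs $x,x'$ of nearly equal determinant. We integrate over the position of the window and count these pairs. The outcome is
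\[
|f(z)|^4\ll \frac{TH}{\theta}+T^2\theta+\frac{T}{H^2\theta^3}+\frac{T^{3/2}H^{1/6}}{\theta^{1/3}} .
\]
For $H=T^{1/5}$ and $\theta=T^{-7/20}$ this is $T^{33/20}$. The last term arises only near CM points of small discriminant. In Section~\ref{sec:ms2} we remove it, and then $H=T^{1/4}$, $\theta=T^{-3/8}$ gives $T^{13/8}$.

\section{Local preliminaries}\label{sec:local}

\subsection{Conventions}

Write $\lambda=\frac14+T^2$ and $q=p^{2n}$. Let $S=\{\infty,p\}$ and $\Oc=\Z[1/p]$. If $n=0$, then $S=\{\infty\}$ and $\Oc=\Z$, and everything concerning $p$ is omitted. Let $\psi$ be the standard character of $\prod_{v\in S}\Q_v$, which is trivial on $\Oc$.

Most parameters have one value for each $v\in S$. We drop the index when working at one place, and print the \emph{product over $S$ in bold}. Put $T_\infty=T$ and $T_p=q$, so that $\bd T\asymp(N\lambda)^{1/2}$. Fix $\alpha\in\{\frac15,\frac14\}$ and choose
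\[
H_v\asymp T_v^{\alpha},\qquad \theta_v\asymp T_v^{-1/4}H_v^{-1/2}.
\]
At $p$ these are powers of $p$ with $1\le H\le p^n$ and $p^{-n}\le\theta\le p^{-1}$. Note that $T\theta^2\gg T^{1/4}$, $T\theta^3\ll1$ and $\theta H\ll1$.

Let $Z=\bd T^\eps$. We write $A\pq B$ for $A\ll_{p,\eps}Z^{O(1)}B$, and call a quantity \emph{negligible} if it is $O_A(\bd T^{-A})$ for every $A$. The constant $c>0$ is small. The constant $C$ is chosen, at each new use, so that $Z^C$ dominates the powers of $Z$ met before. All heights are bounded by a power of $\bd T$, so dyadic decompositions and divisor bounds cost $\pq1$.

A function on a box is \emph{flat} if, after the box is rescaled to unit size, its real derivatives of order $i\ge0$ are $\ll_iZ^{O(i+1)}$ and it is invariant under $p$-adic translations of size $Z^{-O(1)}$. By Fourier inversion, the variables of a compactly supported flat function can be separated at a cost $\pq1$.

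Write a matrix as $\gamma=t+x$ with $x$ traceless, and put $D=Q(x)=-\det x$. Thus $\det\gamma=t^2-D$. We use the coordinates
\begin{align*}
v=\infty&:\quad x=\begin{pmatrix}x_1&x_2-x_0\\x_2+x_0&-x_1\end{pmatrix},& E&=x_1^2+x_2^2,& \kappa&=x_0^2,\\
v=p&:\quad x=\begin{pmatrix}x_0&x_1\\x_2&-x_0\end{pmatrix},& E&=x_1x_2,& \kappa&=-x_0^2 .
\end{align*}
In both cases $E=D+\kappa$. Let $|x_P|$ be the norm of $x_P=(x_1,x_2)$, and let $|\gamma|=\max(|t|,|x_0|,|x_P|)$.

\subsection{Admissible weights}

For $T^{-1}\le\delta\le1$ put
\[
\mu=\max(\delta,\theta),\qquad L_v=\Big(\frac TH\Big)^{1/2}\min\Big(H,\frac1\delta\Big),\qquad
\rho=\begin{cases}1/(T\delta),&\delta\le\theta,\\ \delta/(T\theta^2),&\theta<\delta\le1/H,\\ T^{-1/2},&\text{otherwise.}\end{cases}
\]
One checks that
\begin{equation}\label{eq:rho}
T\delta\rho^2\ll1,\qquad T\rho\min(\delta,\theta^2/\delta)\ll1,\qquad L_v\theta\gg1,\qquad L_v^2\delta\ll T .
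\end{equation}
For a parameter $\tau$ with $|\tau|\asymp T$, define
\[
\Psi_a(D_1,D_2)=2\tau\artanh\frac{a}{\sqrt{D_1}+\sqrt{D_2}} .
\]
At $p$, the square roots and $\tau$ may lie in the unramified quadratic extension, but their products lie in $\Q_p$. If $t_1^2-D_1=t_2^2-D_2$ and $a=t_1-t_2$, then cross-multiplication gives
\begin{equation}\label{eq:mediant}
\frac{t_1+\sqrt{D_1}}{t_2+\sqrt{D_2}}=\frac{\sqrt{D_1}+\sqrt{D_2}+a}{\sqrt{D_1}+\sqrt{D_2}-a}.
\end{equation}

\begin{defn}
A function $k=\ef(t,D)\,k^\circ(t,x)$ supported on $|\gamma|\asymp1$, $|x_0|\pq\theta$, $|x_P|\pq\delta$ is \emph{admissible of width $\delta$} if it has one of the following types.
\begin{itemize}
\item[0.] $T\le Z^C$, $\ef=1$, and $k^\circ$ is flat.
\item[I.] $\delta\le Z^C\theta$, $\ef=1$, and
\begin{equation}\label{eq:kcirc}
k^\circ=(T\delta)^{-1/2}W_1(t)W_2(x)\,\psi(\tau J(x)/t),
\end{equation}
where $W_1$ is flat and supported on $|t|\asymp1$, and $W_2$ is flat on the box $\theta\times\delta\times\delta$. Here $J=\sqrt E$ and $|E|\asymp\delta^2$, except that $J=0$ if $\delta=1/T$.
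\item[II.] $\delta>Z^C\theta$, and \eqref{eq:kcirc} holds with $J=\sqrt E-\sqrt D$. At $p$ we have $|x_1|=|x_2|=\delta$ on the support.
\item[III.] $\delta=1$, $k^\circ\pq\min(\theta,T^{-1/2}/|t|)$, and $k^\circ$ is flat in $t$ on balls of radius $\rho$, uniformly in $x$.
\end{itemize}
In types I--III, $t$ is confined to a ball of radius $c$. In types II and III, $\sqrt D$ is confined to a ball of radius $c\delta$ about a point of size $\asymp\delta$, we have $|\ef|=1$, and
\begin{equation}\label{eq:cocycle}
\ef(t_1,D_1)\overline{\ef(t_2,D_2)}=\psi(\Psi_{t_1-t_2}(D_1,D_2))\qquad\text{whenever }t_1^2-D_1=t_2^2-D_2 .
\end{equation}
In types 0 and I we put $\Psi_a=0$, so that \eqref{eq:cocycle} always holds.
\end{defn}

By \eqref{eq:rho}, $k^\circ$ is flat in $t$ at scale $\rho$ in every type. Moreover $\int|k^\circ|^2dt\pq\af$, where $\af=(T\delta)^{-1}$ in types I and II, and $\af=\theta T^{-1/2}$ in type III. At a place of type 0 all local parameters are $Z^{O(1)}$, and we treat it as type III.

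The \emph{piece of width $\delta$} is the region $|\gamma|\asymp1$, $|x_P|\asymp\delta$. For $\delta=1/T$ the second condition is replaced by $|x_P|\le Z^2/T$. At $p$ we always take $|\gamma|=1$. A \emph{combination} of admissible weights is an integral, of total mass $\pq1$, of functions $b(\det\gamma)k(\gamma)$ with $|b|\le1$ and $k$ admissible. We allow an error that is negligible for $|\det\gamma|\ge\bd T^{-O(1)}$.

\begin{lemma}\label{lm:shape}
Let $\delta\le c$ (or $\delta\le1/p$ at $p$), and let $W$ be flat and supported on $|t|\asymp1$, $|x_0|\pq\theta$, $|x_P|\asymp\delta$, $|E|\asymp\delta^2$. At $p$ assume $|x_1|=|x_2|=\delta$ on the support. Then
\[
(T\delta)^{-1/2}\,W(t,x)\,\psi\Big(\tau\artanh\sqrt{E/(t^2+\kappa)}\Big)
\]
is a combination of weights of type I or II.
\end{lemma}

\begin{proof}
If $\delta\le Z^C\theta$, the inverse hyperbolic tangent is $\sqrt E/t+O(\mu^3)$. Otherwise, note that its derivative in $\kappa$ at fixed $t$ and $D$ is $\frac12((t^2+\kappa)(D+\kappa))^{-1/2}$. Hence it equals
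\[
\artanh(\sqrt D/t)+(\sqrt E-\sqrt D)/t+O(Z^{O(1)}\theta^4/\delta).
\]
The errors are analytic and $\pq1/T$, so they contribute flat factors. In the second case we take $\ef=\psi(\tau\artanh(\sqrt D/t))$, and \eqref{eq:cocycle} follows from \eqref{eq:mediant}. It remains to localise and to separate variables.
\end{proof}

\section{Archimedean kernels}\label{sec:arch}

Let $F$ be a radial probability density on $\mathbb H$, obtained by rescaling a fixed bump function to the ball of radius $r_0=1/(T\theta)$ about $i$. Let $\Phi_r$ be the spherical function. If $\phi$ is an eigenfunction with spectral parameter $T$, then its mean over the circle of radius $d$ about $i$ is $\Phi_T(d)\phi(i)$. By Cauchy--Schwarz and the asymptotic formula for $\Phi_T$,
\begin{equation}\label{eq:archlower}
\int F|\phi|^2\ge|\phi(i)|^2\int F|\Phi_T|^2\gg\theta\,|\phi(i)|^2 .
\end{equation}
Choose $g_w\in\mathrm{SL}_2(\mathbb R)$ with $g_wi=w$, and put
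\[
\Theta_r(\gamma)=\int F(w)\,\Phi_r(g_w^{-1}\gamma g_w)\,dw .
\]
Here $\Phi_r$ is regarded as a bi-$\mathrm O(2)$-invariant function on $\mathrm{PGL}_2(\mathbb R)$.

\begin{prop}\label{pr:arch}
Let $r$ be real with $|r-T|\le ZH$. On the piece of width $\delta$, the function $|\det\gamma|^{-1/2}\Theta_r(\gamma)$ is a combination of admissible weights of that width.
\end{prop}

\begin{proof}
Put $m=\det\gamma$. Suppose first that $T\le Z^C$. The function $\Phi_r$ depends only on $\xi=\operatorname{tr}({}^t\gamma\gamma)/|m|$, and $\xi^i\partial_\xi^i\Phi_r\ll_i(1+|r|)^{O(i)}\xi^{-1/2}\log(2\xi)$. Localising $m$ dyadically and separating it from $\gamma$ gives weights of type 0.

Now let $T>Z^C$. Realise the principal series on homogeneous functions on $\mathbb R^2=\mathbb C$, where $\gamma$ acts by $\zeta\mapsto(t+ix_0)\zeta+(x_1+ix_2)\bar\zeta$. This gives
\begin{equation}\label{eq:circle}
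\Theta_r(\gamma)=\frac1{2\pi}\int_0^{2\pi}\Big(\frac{|m|^{1/2}}{|\omega|}\Big)^{1+2ir}\chi_r(\arg\omega)\,d\phi,\qquad\omega=(t+ix_0)+|x_P|e^{i\phi},
\end{equation}
where $\chi_r(\vartheta)=\int F(w)|g_w^{-1}e^{i\vartheta}|^{-1-2ir}|g_w^{-1}1|^{-1+2ir}dw$. The phase in this last integral has gradient $\asymp T|\sin\vartheta|$, and its higher derivatives are $O(T|\sin\vartheta|)$. Integration by parts gives
\[
\chi_r^{(i)}(\vartheta)\ll_{i,A}\theta^{-i}(1+|\sin\vartheta|/\theta)^{-A}.
\]

\emph{The case $\delta\le c$.} If $\delta=1/T$, the integrand in \eqref{eq:circle} is flat, and it is negligible unless $|x_0|\pq\theta$. Otherwise the phase has size $T\delta$ and two non-degenerate critical points. At these, $|\omega|=\sqrt{t^2+\kappa}\pm\sqrt E$ and $\arg\omega=\arg(t+ix_0)$. The amplitude varies at scale $\min(1,\theta/\delta)\gg(T\delta)^{-1/2}$. So only arcs of length $Z(T\delta)^{-1/2}$ about the critical points contribute. On them the integrand is flat once the critical value is removed. We obtain two terms as in Lemma~\ref{lm:shape}, with $\tau=\pm r/\pi$.

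\emph{The case $\delta\asymp1$.} The argument $d$ of $\Phi_r$ satisfies $e^d=(\sqrt{t^2+\kappa}+\sqrt{D+\kappa})^2/|m|$. Conjugation by $g_w$ fixes $t$ and $D$, and moves $x_0$ with gradient $\asymp1$. Also $|\partial d/\partial x_0|\gg|x_0|$. If $|x_0|\ge Z\theta$, we insert the asymptotic formula for $\Phi_r$ and integrate by parts in $w$. Since $T|x_0|r_0\ge Z$, the result is negligible.

So assume $|x_0|\le Z\theta$, whence $D\asymp1$. Localise $t$ and $D$, and choose the sign of $\sqrt D$ so that $|t+\sqrt D|\gg1$. The line of angle $\vartheta$ meets the circle in \eqref{eq:circle} at $\varrho e^{i\vartheta}$ and $(m/\varrho)e^{i\vartheta}$, where
\[
\varrho=t_\vartheta+\sqrt{t_\vartheta^2-m},\qquad t_\vartheta=t\cos\vartheta+x_0\sin\vartheta .
\]
Up to a negligible error, therefore,
\[
\frac{\Theta_r(\gamma)}{|m|^{1/2}}=\frac1{2\pi}\sum_\pm|m|^{\mp ir}\int_{|\vartheta|\pq\theta}|\varrho|^{\pm2ir}\frac{\chi_r(\vartheta)}{|t_\vartheta^2-m|^{1/2}}\,d\vartheta .
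\]
Take $\ef=|t+\sqrt D|^{\pm2ir}$. This satisfies \eqref{eq:cocycle} by \eqref{eq:mediant}. The function $\log|\varrho/(t+\sqrt D)|$ and its $t$-derivatives are $\pq\theta^2$. So each $t$-derivative of $k^\circ$ costs $\pq T\theta^2\ll1/\rho$. Finally $|\partial_\vartheta^2\log|\varrho||\asymp|t|$ unless $|t|\pq\theta^2$. The second derivative test now bounds the integral by $\min(\theta,(T|t|)^{-1/2})$, up to $Z^{O(1)}$. This gives type III.
\end{proof}

Let $\pi$ be the representation generated by $f$. Let $\sigma_\infty$ have spectral parameter $r$, and let $\iota\in\{0,1\}$ be its parity relative to that of $\pi_\infty$. Then
\[
\Gc_\infty(s;r,\iota):=\frac{L(s,\pi_\infty\times\sigma_\infty)}{L(1-s,\pi_\infty\times\sigma_\infty)}=\Gamma_\iota(s,r-T)\,\Gamma_\iota(s,r+T),
\]
where $\Gamma_\iota(s,u)=2(2\pi)^{-2s}\Gamma(s+iu)\Gamma(s-iu)(\cosh\pi u+(-1)^\iota\cos\pi s)$. The root number is $1$. Put
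\[
h_\infty(r)=\frac{r^2+1/4}{T^2}\sum_\pm e^{-(r\pm T)^2/H^2}.
\]
Let $\Gc$ be either $\Gc_\infty$ or the constant $(TH)^{2s-1}$. With $\iota_\pi$ the parity of $\pi_\infty$, define
\[
f_\infty(\gamma;s)=\sum_\iota\sgn(\det\gamma)^{\iota+\iota_\pi}\int_{\mathbb R}h_\infty(r)\,\Gc\,\Theta_r(\gamma)\,r\tanh(\pi r)\,dr .
\]

\begin{lemma}\label{lm:archsupp}
If $\operatorname{Re}s=A\ge2$ is an integer and $\delta=|x_P|/|\gamma|$, then
\[
f_\infty(\gamma;s)\ll_Ae^{O(|s|)}T^{O(1)}\big(T\min(H,1/\delta)\big)^{2A}\big(|\det\gamma|/|\gamma|^2\big)^{A-1}.
\]
If $\operatorname{Re}s=\eps$, then $\int|h_\infty\Gc\,r|\,dr\pq e^{O(|s|)}$.
\end{lemma}

\begin{proof}
By Stirling's formula,
\[
\partial_u^i\Gamma_\iota(s,u)\ll e^{O(|s|)}(1+|u|)^{2\operatorname{Re}s-1-i}
\]
in a strip $|\operatorname{Im}u|\le A-1$ when $\operatorname{Re}s=A$, and for real $u$ when $\operatorname{Re}s=\eps$. The second assertion follows.

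For the first, shift the contour by $A-1$ and integrate by parts $2A$ times. The Fourier transform of $h_\infty\Gc$ at $\xi>0$, and its derivative, are then
\[
\ll e^{O(|s|)}T^{O(1)}\big(T\min(H,1+1/\xi)\big)^{2A}e^{-(A-1)\xi}.
\]
The inverse Abel transform carries this bound over to the spherical kernel at distance $d\ge1/H$. For smaller $d$ the trivial bound suffices. Now $e^d\asymp|\gamma|^2/|\det\gamma|$, and $d\gg\delta$ if $\det\gamma>0$. Conjugation by $g_w$ changes $d$ by $O(r_0)=O(1/H)$. This settles the case $\det\gamma>0$.

If $\det\gamma<0$, only the difference of the two parities occurs. It decays exponentially in $||r|-T|$, so the same argument applies with $H$ replaced by $1$.
\end{proof}

\section{Non-archimedean kernels}\label{sec:padic}

We first recall the localised vectors of \cite[\S4.4]{AT}. Let $\Ec=\Q_p[\sqrt\Delta]$, where $\Delta$ is $1$ or a non-square unit, and embed it by $a+b\sqrt\Delta\mapsto\left(\begin{smallmatrix}a&b\\b\Delta&a\end{smallmatrix}\right)$. A character $\chi$ of $\Ec^\times/\Q_p^\times$ of conductor exponent $2n$ gives a representation $\sigma_\chi$. It is supercuspidal if $\Ec$ is a field. If $\Ec=\Q_p^2$ and $\chi(a_1,a_2)=\chi_1(a_1/a_2)$, it is $\chi_1\boxplus\chi_1^{-1}$. Our $\pi_p$ is of this form. For $z\in p\sqrt\Delta\,\Z_p$ we have $\chi(1+z)=\psi(\tau\artanh z)$ with $|\tau|=q$.

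Decompose $\gamma=\gamma_\Ec+\gamma_\perp$ orthogonally for the trace form. There is a unit vector $v\in\sigma_\chi$ with
\begin{equation}\label{eq:mc}
\mf(\gamma):=\langle\sigma_\chi(\gamma)v,v\rangle=\frac{|\det\gamma|^{1/2}}{|\gamma|}\,\chi(\gamma^*)\,\mathbf 1_{|\gamma_\perp|\le p^{-n}|\gamma|}.
\end{equation}
Here $\gamma^*=\gamma_\Ec$, unless $\Ec$ is split and the two coordinates of $\gamma_\Ec$ have different sizes. In that case the smaller coordinate is altered so that $\gamma^*$ has norm $\det\gamma$.

If $\Ec$ is a field, $v$ is the minimal vector and \eqref{eq:mc} is \cite[Prop.~3.2]{HNS}. If $\Ec$ is split, $v$ is the microlocal lift vector. By \cite[\S4.4.2]{AT}, its matrix coefficient is supported on $K(n)\Ec^\times K(n)$, and it is an eigenvector of the principal congruence subgroup $K(n)$. The values on $\Ec^\times$ are read off from the induced model, in which $v$ is a multiple of the indicator function of $p^n\Z_p$.

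Write $d_u=\operatorname{diag}(u,1)$ and $\bar v=\avg_{|u-1|\le\theta}\sigma_\chi(d_u)v$. Define the positive operator
\[
\mathcal A_\chi=p^n\theta\avg_{s\in\Z_p^\times}\ \langle\,\cdot\,,\sigma_\chi(d_s)\bar v\rangle\,\sigma_\chi(d_s)\bar v .
\]
Let $v^\circ$ be the unit vector fixed by the matrices in $\GL_2(\Z_p)$ that are diagonal modulo $q$. It is a translate of the new-vector. By \eqref{eq:mc}, the average of $\sigma_\chi(d_s)\bar v$ is fixed by this group and has squared norm $\asymp p^{-n}$. So Cauchy--Schwarz gives
\begin{equation}\label{eq:plower}
\mathcal A_\chi\gg\theta\,\langle\,\cdot\,,v^\circ\rangle v^\circ .
\end{equation}
The associated kernel is
\begin{equation}\label{eq:pker}
\Theta_\chi(\gamma)=\operatorname{tr}(\sigma_\chi(\gamma)\mathcal A_\chi)=p^n\theta\avg_{s}\avg_{|u-1|\le\theta}\mf(d_s^{-1}\gamma d_ud_s).
\end{equation}

\begin{prop}\label{pr:padic}
On the piece of width $\delta$, the function $|\det\gamma|^{-1/2}\Theta_\chi(\gamma)$ is a combination of admissible weights of that width.
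\end{prop}

\begin{proof}
By \eqref{eq:mc}, this function is a sum of at most two products of a unimodular function of $\det\gamma$ with a function that is invariant modulo $q$. This covers $q\le Z^C$. In general, the support condition in \eqref{eq:pker} reads
\begin{equation}\label{eq:psupp}
|(t+x_0)u-(t-x_0)|\le p^{-n},\qquad|x_1/s-x_2us/\Delta|\le p^{-n}.
\end{equation}
In particular $|x_0|\le\theta$.

\emph{The case $\delta<1$.} The first condition confines $u$ to a coset of $1+p^n\Z_p$, and this group fixes $v$. With $b_1=x_1/(t-x_0)$ and $b_2=x_2/(t+x_0)$, we obtain
\[
\Theta_\chi(\gamma)=\avg_s\psi\Big(\tau\artanh\big(\tfrac12\sqrt\Delta\,(b_1/s+b_2s/\Delta)\big)\Big).
\]
We have dropped the second condition, because the range it excludes is non-stationary and contributes zero. For $\delta=1/q$ this function is flat. Otherwise the critical points are given by $s^2=\Delta b_1/b_2$. They exist only if $|x_1|=|x_2|$ and $E/\Delta$ is a square, and they are non-degenerate. By $p$-adic stationary phase, each contributes $(q\delta)^{-1/2}\psi(\pm\tau\artanh\sqrt{b_1b_2})$ times a normalised Gauss sum that depends only on leading digits. Since $b_1b_2=E/(t^2+\kappa)$, Lemma~\ref{lm:shape} applies.

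\emph{The case $\delta=1$.} Now \eqref{eq:psupp} forces $|D|=1$, and confines $s$ to two cosets of $1+p^n\Z_p$. On them we may take
\[
\gamma_\Ec=\sqrt u\,(t_u\pm\sqrt E),\qquad t_u=\tfrac12\big((t+x_0)\sqrt u+(t-x_0)/\sqrt u\big)=t+O(\theta^2).
\]
Up to a function of $\det\gamma$, the value $\chi(\gamma^*)$ is $\tilde\chi(t_u+\sqrt E)^{\pm1}$. Here $\tilde\chi=\chi$ in the field case. In the split case $\tilde\chi=\chi_1^2$, and the sign of $\sqrt E$ is chosen to make the argument a unit. Take $\ef=\tilde\chi(t+\sqrt D)^{\pm1}$. This satisfies \eqref{eq:cocycle} by \eqref{eq:mediant}.

The ratio $(t_u+\sqrt E)/(t+\sqrt D)$ has $t$-derivative $O(\theta^2)$. So its character value, like the first condition in \eqref{eq:psupp}, is invariant under translations of $t$ by $c\rho$. That condition holds for a proportion $\ll\min(1,p^{-n}/(\theta|t|))$ of the $u$. Thus $k^\circ\ll\min(\theta,q^{-1/2}/|t|)$, and we have type III.
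\end{proof}

Our local family consists of the $\sigma_{\chi\eta}$, where $\pi_p=\sigma_\chi$ and $\eta$ is a unitary character of $\Ec^\times/\Q_p^\times$ of conductor $p^i\le H$. It contains every unitary representation in the Bernstein components that it meets. Its Plancherel measure $d^*\eta$ gives mass $\asymp q$ to each connected component, with constant density \cite{Wa}.

The parameter of $\pi_p\times\sigma_{\chi\eta}$ is induced from $\chi^2\eta\oplus\eta^{-1}$. Its root number is $1$; in the field case this follows from \cite{FQ}. Hence the local factor in the functional equation is
\[
\Gc_p(s;\eta)=\begin{cases}(qp^i)^{2s-1},&i\ge1,\\ q^{2s-1}L_p(s)/L_p(1-s),&i=0 .\end{cases}
\]
Here $L_p(s)^{-1}$ is $1-p^{-2s}$ in the field case, and $\prod_\pm(1-\eta_1(p)^{\pm1}p^{-s})$ in the split case. Let $\Gc$ be either $\Gc_p$ or the constant $(qH)^{2s-1}$, and put
\[
f_p(\gamma;s)=\int\Gc\;\overline{\Theta_{\chi\eta}(\gamma)}\,d^*\eta .
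\]
For large $\operatorname{Re}s$, Plancherel inversion shows that $f_p$ acts on $\sigma_{\chi\eta}$ as $\Gc\mathcal A_{\chi\eta}$, and that it annihilates all other irreducible unitary representations.

\begin{lemma}\label{lm:psupp}
If $\operatorname{Re}s=A\ge2$, $|\gamma|=1$ and $\delta=|x_P|$, then
\[
f_p(\gamma;s)\ll_Aq^{O(1)}\big(q\min(H,1/\delta)\big)^{2A}|\det\gamma|^A .
\]
If $\operatorname{Re}s=\eps$, then $\int|\Gc|\,d^*\eta\pq1$.
\end{lemma}

\begin{proof}
The second assertion is immediate. For the first, note that $\eta$ enters \eqref{eq:mc} only through $\eta(\gamma^*)$. By orthogonality, the characters of conductor $p^i>1$ contribute only if $|\det\gamma|=1$ and $\delta\le p^{1-i}$. For the constant weight, the whole integral vanishes unless $|\det\gamma|=1$ and $\delta\le1/H$. The unramified $\eta$ contribute a Fourier coefficient of $\Gc_p$ of index $\pm\log_p|\det\gamma|$, and this is $\ll_Aq^{2A}|\det\gamma|^A$.
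\end{proof}

\section{Amplification and counting}\label{sec:amp}

Let $\varphi\in\pi$ be the unit vector that is spherical away from $p$ and equals $v^\circ$ at $p$. By strong approximation, $\|f\|_\infty/\|f\|_2$ is the supremum of $|\varphi(g)|$ over $g=g_\infty g_p$ of the following shape. We have $g_p\in\GL_2(\Z_p)$, the matrix $g_\infty$ is upper triangular, and $g_\infty i$ lies in the standard fundamental domain. Let $y$ be its imaginary part. We quote
\begin{equation}\label{eq:fourier}
|\varphi(g)|\pq\bd T^{1/6}+(\bd T/y)^{1/2}
\end{equation}
from \cite[Prop.~A.1]{AT}; for $N=1$ see \cite{Te}. This allows us to assume
\begin{equation}\label{eq:y}
y\le\bd\theta^{-1/2}.
\end{equation}
From now on, the coordinates of a rational matrix $\gamma$ at $v$ are those of $g_v^{-1}\gamma g_v$.

\subsection{A long amplifier}

For an integer $m\ne0$, let $m'$ be the part of $|m|$ prime to $p$. We use the standard bounds \cite{HL,Iw,Mo}
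\begin{equation}\label{eq:RS}
\operatorname*{Res}_{s=1}L^S(s,\pi\times\pi)\sq1,\qquad\sum_{0<|m|\le M}|\lambda_\pi(m')|^2\pq M\quad(M\le\bd T^{O(1)}).
\end{equation}

\begin{prop}\label{pr:amp}
We have
\[
\bd\theta\,|\varphi(g)|^2\pq1+\sup\frac1L\sum_{m\ne0}|\lambda_\pi(m')|\,\Big|\sum_{\substack{\gamma\in M_2(\Z)\\\det\gamma=m}}k_\infty(\gamma/L)\,k_p(\gamma)\Big| .
\]
The supremum is over admissible weights $k_v$ of any widths $\delta_v$, and over $1\ll L\pq\bd L=\prod_vL_v$.
\end{prop}

\begin{proof}
Let $\sigma$ be a cuspidal or Eisenstein representation of $\mathrm{PGL}_2$ that is unramified outside $S$, has an $\mathrm{SO}(2)$-fixed vector, and has $\sigma_p$ in our local family. The function
\[
L^S(s,\pi\times\sigma)=\zeta^S(2s)\sum_{m=m'}\lambda_\pi(m)\lambda_\sigma(m)m^{-s}
\]
is entire unless $\sigma=\pi$, when it has a simple pole at $1$. Its value at $1-s$ is $\Gc_\infty\Gc_p$ times its value at $s$. Put $G_0(s)=(2s-1)e^{(s-1)^2}$ and $\mathcal N=\bd T\bd H$. Shifting the contour in $\int L^S(s,\pi\times\sigma)G_0(s)\mathcal N^{s-1}ds$ gives
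\begin{multline}\label{eq:afe}
\mathbf 1_{\sigma=\pi}\operatorname*{Res}_{s=1}L^S(s,\pi\times\pi)\\
=\sum_{m=m'}\lambda_\pi(m)\lambda_\sigma(m)\int_{(A)}\frac{\zeta^S(2s)}{(m\mathcal N)^s}\Big(G_0(s)\,\mathcal N^{2s-1}-G_0(1-s)\,\Gc_\infty\Gc_p\Big)\frac{ds}{2\pi i}.
\end{multline}

Let $\phi$ run over an orthonormal basis of the vectors in $\sigma$ that are spherical away from $p$, and put
\[
B_\sigma=\int F(w)\sum_\phi(\mathcal A\phi)(gg_w)\overline{\phi(gg_w)}\,dw ,
\]
where $\mathcal A$ is the operator of Section~\ref{sec:padic} for $\sigma_p$. By \eqref{eq:archlower} and \eqref{eq:plower}, $B_\pi\gg\bd\theta|\varphi(g)|^2$. Multiply \eqref{eq:afe} by $h_\infty(r_\sigma)B_\sigma$ and integrate over the spectrum. The one-dimensional representations may be included on the right, since $h_\infty(i/2)=0$. For large $A$ everything converges absolutely. The pretrace formula and \eqref{eq:RS} then bound $B_\pi$, up to $Z^{O(1)}$, by two sums of the form
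\[
\sum_\gamma\frac{\lambda_\pi(m')}{\sqrt{m'}}\int_{(A)}\frac{\zeta^S(2s)\,G_1(s)}{(m'\mathcal N)^s}\,f_\infty(\gamma;s)f_p(\gamma;s)\,ds .
\]
Here $G_1(s)$ is $G_0(s)$ or $G_0(1-s)$, the matrix $\gamma\in M_2(\Z)$ has $|\gamma|_p=1$, and $m=\det\gamma\neq0$.

Decompose smoothly and dyadically according to $|\gamma|_\infty\asymp L$ and the widths $\delta_v$. By Lemmas~\ref{lm:archsupp} and~\ref{lm:psupp}, each term is $\ll_A(\bd TL)^{O(1)}(\bd L/L)^{2A}$. So the pieces with $L>Z\bd L$ are negligible.

In the remaining pieces, move the contour to $\operatorname{Re}s=\eps$ for each $\gamma$. No pole is crossed, because $G_1(1/2)=0$. Now take the integrals over $s$, $r$ and $\eta$ outside the sum. Their total mass is $\pq1$, and $||r|-T|\le ZH$ up to a negligible error. Finally apply Propositions~\ref{pr:arch} and~\ref{pr:padic}, noting that $|m|_\infty|m|_p=m'$.
\end{proof}

\subsection{Counting results}

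Let $\Lambda$ be the module of traceless matrices over $\Oc$, and let $\langle\,,\rangle$ be the bilinear form with $\langle x,x\rangle=Q(x)$. Put $\nf=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, so that $\nf^\perp$ consists of the upper triangular elements. Conjugating by $g_\infty$ shows that the height $\|x\|=\prod_v|x|_v$ of $x\in\Lambda$ satisfies
\begin{equation}\label{eq:heights}
\|\nf\|\asymp1/y,\qquad\|x\|\gg1\ \text{ if }x\notin\Q\nf,\qquad\|x\|\gg y\ \text{ if }x\notin\nf^\perp .
\end{equation}
Let $\Bc(R,U)$ be the box defined by $|x_P|_v\le R_v$ and $|x_0|_v\le U_v$ for $v\in S$. The condition at $p$ cuts out a $\Z$-lattice, so the geometry of numbers applies. Dilations of a box act at the real place. A rational line contains $\pq1$ primitive vectors of $\Lambda$ in any given box.

\begin{lemma}\label{lm:lines}
Let $\Bc=\Bc(R,U)$, and let $\ell^*$ be the first minimum of $\Bc(1/R,1/U)$.
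\begin{itemize}
\item[(a)] For $l\ge1$, the number of primitive vectors in $l^{-1}\Bc$ is $\pq1+l^{-2}\bd R^2\bd U(1+1/\ell^*)$. Moreover
\[
\bd R^2\bd U/\ell^*\ll\prod_vR_v\max(R_v,U_v)+y\bd R\bd U .
\]
\item[(b)] If $w$ is primitive, the number of primitive vectors in $w^\perp\cap\Bc$ is
\[
\pq1+\bd R^2\bd U\Big/\prod_v\max(R_v|w_P|_v,U_v|w_0|_v).
\]
The number of all lattice points in $w^\perp\cap\Bc$ obeys the same bound with $1/\ell_1$ added, where $\ell_1$ is the first minimum of $w^\perp\cap\Bc$.
\end{itemize}
\end{lemma}

\begin{proof}
If the second minimum of a body exceeds $1$, all its lattice points are collinear. Otherwise Minkowski's second theorem and transference give the first bound in (a).

Let $\cf$ realise $\ell^*$. If $Q(\cf)\ne0$, the product formula gives $\ell^*\gg\prod_v\min(R_v,U_v)$. If $Q(\cf)=0$, then $|\cf_0|_v\le|\cf_P|_v$ for all $v$, and \eqref{eq:heights} gives $\ell^*\gg\bd R/y$. This proves (a).

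The quotient in (b) is the volume of $\Bc$ divided by the length of its image under $\langle\,\cdot\,,w\rangle$. It is therefore comparable to the area of $w^\perp\cap\Bc$ divided by the covolume of the lattice $w^\perp$. So (b) is the usual estimate in the plane.
\end{proof}

The next lemma is close in spirit to the type II estimates of \cite{KNS}.

\begin{lemma}\label{lm:pairs}
Let $M_v=\max(R_v,X_v)$ and $\Pi_v\pq R_vM_v$. Suppose that $\bd X\sq1$ and $y\pq\bd M$. Fix $h$, and for each $v$ a ball in $\Q_v$ of radius $\Pi_v$. Consider the pairs of lattice points $u,w\in\Bc(R,X)$, not both in $\nf^\perp$, such that $\langle u,w\rangle=h$ and $u_0w_0$ lies in these balls. Their number is
\[
\pq\bd M+\bd R\bd M(\bd X+\bd\Pi).
\]
\end{lemma}

\begin{proof}
By symmetry assume $w\notin\nf^\perp$. Fixing $w$ and taking differences of the $u$, we reduce to $h=0$ and $|u_0w_0|_v\ll\Pi_v$. The pairs with $u=0$ number $\pq\sum_{l\ll\bd M}(1+\bd R\bd M\bd X/l^2)$ by Lemma~\ref{lm:lines}(a), which is acceptable.

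In the other pairs, neither vector lies in $\Q\nf$. This is all that we use from now on, so the situation is symmetric again. After a dyadic decomposition, $u\in\Bc(R,U)$ and $w\in\Bc(R,V)$, where $U,V\ll X$ and $UV\ll\Pi$. Write $u=ku'$ and $w=lw'$, with $u',w'$ primitive and with $k\asymp K$, $l\asymp K'$ positive integers prime to $p$. We may assume $K\le K'$.

Fix the dyadic size $\xi_v$ of $\max(R_v|w_P|_v,U_v|w_0|_v)$. Then $w$ lies in a bounded dilate of $\Bc(R',V')$, where $R'=\min(R,\xi/R)$ and $V'=\min(V,\xi/U)$. Put $M'=\max(R',V')$ and $\mathcal V=\bd R'\bd M'+\bd M\bd R'\bd V'$. By Lemma~\ref{lm:lines}, the number of pairs is
\[
\pq KK'\Big(1+\frac{\mathcal V}{K'^2}\Big)\Big(1+\frac{\bd R^2\bd UK'}{K^2\bd\xi}\Big)\ll KK'+\mathcal V+\frac{\bd R^2\bd U}{\bd\xi}(K'^2+\mathcal V).
\]
By \eqref{eq:heights}, $K'\ll\bd M'$ and $KK'\ll\prod_v\max(R,U)\max(R,V)\pq\bd R\bd M$. Also $\mathcal V\pq\bd R\bd M\bd X$. Finally, at each place we have $M'^2\le\xi\max(1,V/U)$ and $R'V'\le\xi V/R$. So the last term is $\pq\bd R^2\bd X+\bd R\bd M\bd\Pi$.
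\end{proof}

\subsection{Reduction to a mean square}

Let $\Kc(m)$ be the inner sum in Proposition~\ref{pr:amp}, restricted to the $\gamma$ that are not upper triangular.

\begin{prop}\label{pr:ms}
Assume \eqref{eq:y}. Suppose that either $\alpha=\frac15$, or $\alpha=\frac14$ and $T_v\le Z$ at all but one place. Then
\[
\sum_m|\Kc(m)|^2\pq\bd T^2\bd\theta^3 .
\]
\end{prop}

\begin{proof}[Proof of Theorems~\ref{th:1} and~\ref{th:2}]
By Cauchy--Schwarz and \eqref{eq:RS}, the sums $\Kc(m)$ contribute $\pq\bd T\bd\theta^{3/2}$ to Proposition~\ref{pr:amp}.

Next consider $\gamma=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$, where $|a|,|d|\ll L$. The Hecke relations give $|\lambda_\pi((ad)')|\le\sum_{e\mid(a',d')}|\lambda_\pi(a'/e)\lambda_\pi(d'/e)|$. For fixed traceless part, the sum of this over $t$ is $\pq L$ by \eqref{eq:RS}. By Lemma~\ref{lm:lines}(b), \eqref{eq:heights} and \eqref{eq:rho}, the number of traceless parts is
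\begin{equation}\label{eq:upper}
\pq y\prod_v(L_v\mu+L_v^2\delta\theta).
\end{equation}
The weight is $\pq(T\delta)^{-1/2}$ in types I and II, and $\pq\theta$ in type III. In each case, its product with the local factor in \eqref{eq:upper} is $\pq\theta(TH)^{1/2}$. Altogether,
\[
|\varphi(g)|^2\pq\bd T\bd\theta^{1/2}+y(\bd T\bd H)^{1/2}\ll\bd T\bd\theta^{1/2},
\]
by \eqref{eq:y} and $H\ll T^{1/4}$. If \eqref{eq:y} fails, the same bound follows from \eqref{eq:fourier}. Thus $|\varphi(g)|\pq\bd T^{33/80}$ for $\alpha=\frac15$, and $|\varphi(g)|\pq\bd T^{13/32}$ for $\alpha=\frac14$.
\end{proof}

\section{The mean square I}\label{sec:ms1}

We divide all real coordinates by $L$. Let $\Oc_i$ be the image of $\Oc$ in $\prod_v\Q_v$ after its real coordinate is divided by $L^i$. A box of volume $V$ contains $O(1+L^iV)$ points of $\Oc_i$. If it is centred at $0$, it contains $O(L^iV)$ non-zero ones. Splitting according to the parity of the trace, we may let $t$ and $x$ run independently over cosets of $\Oc_1$ and $\Lambda$. Put
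\[
G(t,D)=\sum_{\substack{x\notin\nf^\perp,\ Q(x)=D}}\ \prod_vk_v^\circ(t,x).
\]
This is defined for all $t\in\prod_v\Q_v$. By \eqref{eq:cocycle}, $\sum_m|\Kc(m)|^2\le\sum_{a\in\Oc_1}\Sigma_a$, where
\[
\Sigma_a=\sum_t\ \sum_{D_1-D_2=2at-a^2}G(t,D_1)\overline{G(t-a,D_2)}\,\psi(\Psi_a(D_1,D_2)).
\]
The support conditions give $|a|_v\pq\mu_v^2$. In types II and III they give $|a|_v\ll c\delta_v^2$.

\subsection{Separating the variables}

Since $G$ is flat in $t$ at scale $\rho$, there is a flat function $\omega$ on the unit box such that
\begin{equation}\label{eq:repro}
G(t,D)=\frac1{\bd\rho}\int G(t',D)\,\omega\Big(\frac{t-t'}\rho\Big)dt'
\end{equation}
up to a negligible error. Indeed, take $\widehat\omega=1$ on a box of radius $Z^C$ and truncate. (At $p$, scaling by a positive number means scaling by a power of $p$ of comparable absolute value.) Cauchy--Schwarz gives
\begin{equation}\label{eq:a0}
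\Sigma_0\pq\Big(L+\frac1{\bd\rho}\Big)\int\sum_D|G(t,D)|^2dt .
\end{equation}
For $a\ne0$ define $\Xi_a(t,D_0)=(\partial_1\Psi_a)(D_0,D_0-2at+a^2)$.

\begin{lemma}\label{lm:CS}
Let $a$ run over a dyadic range $|a|_v\asymp A_v$. Then, up to a negligible error, $\sum_a|\Sigma_a|\pq\sup_W\sum_a\Sc_a$, where $W$ runs over flat functions on a box of size $O(1)$ and
\[
\Sc_a=\frac1{\bd\rho}\iint\sum_{r\bmod2a}\Big|\sum_{D\equiv r}W\Big(\frac{D-D_0}{A\rho}\Big)G(t,D)\,\psi\big(D\,\Xi_a(t,D_0)\big)\Big|^2\,\frac{dD_0}{\bd A\bd\rho}\,dt .
\]
\end{lemma}

\begin{proof}
In $\Sigma_a$ we have $t=(D_1-D_2+a^2)/2a$. So the sum over $t$ amounts to a congruence condition on $D_1-D_2$ modulo $2a$. Apply \eqref{eq:repro} to both factors. They become $G(t',D_1)$ and $G(t''-a,D_2)$, where $t',t''=t+O(\rho)$. Next insert a continuous partition of unity, with measure $dD_0/(\bd A\bd\rho)$, that localises $D_1$ to $D_0+O(A\rho)$. Put $D_0'=D_0-2at''+a^2$. Then $D_2=D_0'+O(A\rho)$.

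Fix $t'$, $t''$ and $D_0$. The second derivatives of $\Psi_a$ are $O(TA/\delta^5)$, and
\[
(TA/\delta^5)(A\rho)^2\ll T\delta\rho^2\ll1 .
\]
The first derivatives at the centre of the cell are $\Xi_a(t',D_0)$ and $-\Xi_{-a}(t''-a,D_0')$, up to $O(1/(A\rho))$. Hence, on the cell,
\[
\psi(\Psi_a(D_1,D_2))=\psi\big(D_1\,\Xi_a(t',D_0)\big)\,\overline{\psi\big(D_2\,\Xi_{-a}(t''-a,D_0')\big)}\times(\text{flat}).
\]
The two factors $\omega$ are also flat functions of $(D_1,D_2)$ on the cell. We separate variables by Fourier inversion. The Fourier transforms have a common majorant of mass $\pq1$, independent of $a,t',t'',D_0$.

For each pair of frequencies, we are left with a sum over residue classes of products $U_1\overline{U_2}$. Here $U_1$ and $U_2$ are inner sums as in $\Sc_a$ and $\Sc_{-a}$. Use $|U_1U_2|\le|U_1|^2+|U_2|^2$. In the first term integrate out $t''$. In the second, change variables from $D_0$ to $D_0'$ and integrate out $t'$. Each time the factor $\bd\rho^{-2}$ becomes $\bd\rho^{-1}$.
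\end{proof}

Now open the square in $\Sc_a$. We get $\bd\rho^{-1}$ times a sum over pairs $x,x'$ such that $h=Q(x)-Q(x')$ is divisible by $2a$ and $|h|_v\ll A_v\rho_v$. The summand is an average over $D_0$, with bounded mass, of $\prod_v\mathcal C_v$, where
\[
\mathcal C_v=\int k_v^\circ(t,x)\overline{k_v^\circ(t,x')}\,\psi\big(h\,\Xi_a(t,D_0)\big)\,dt .
\]
Primes will denote the quantities attached to $x'$. With $u=x+x'$ and $w=x-x'$, we have $h=\langle u,w\rangle$ and $\kappa-\kappa'=\pm u_0w_0$.

\begin{lemma}\label{lm:corr}
Put $Y=1+T|h|A^2/\delta^5$ in type II, and $Y=1$ otherwise. Then $\mathcal C_v\pq\af Y^{-1/2}$. In types I and II, $\mathcal C_v$ is negligible unless $T|J-J'|\pq Y$. In that case $u_0w_0$ lies in a ball of radius $\pq Y\delta/T$ whose centre depends only on $h$.
\end{lemma}

\begin{proof}
In type III use Cauchy--Schwarz. In type I the phase is $\tau(J-J')/t$, and we integrate by parts. The condition $T|J-J'|\pq1$ gives $E-E'=h+\kappa-\kappa'\pq\delta/T$. This also holds when $\delta=1/T$.

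In type II put $b=a/D_0$, so that $|b|\ll c$. Differentiating $\Psi_a$ gives
\begin{equation}\label{eq:Xi}
\Xi_a(t,D_0)=-\frac{\tau a}{2D_0^{3/2}}\Big(1-bt+\sqrt{1-2bt+b^2D_0}\Big)^{-1}=-\frac{\tau a}{4D_0^{3/2}}\big(1+bt+O(b^2)\big),
\end{equation}
where the error term is a power series divisible by $b^2$. Up to a constant, the phase is therefore
\[
Y_1/t+Y_2\,(t+O(c)),\qquad Y_1=\tau(J-J'),\quad Y_2=-\tau ha^2/(4D_0^{5/2}),
\]
and the term $O(c)$ has derivatives $O(c)$. Unless $|Y_1|\asymp|Y_2|$, the first derivative has size $|Y_1|+|Y_2|$. If $|Y_1|\asymp|Y_2|$, the second derivative has this size. The real and $p$-adic derivative tests give the first two claims. For the last claim, note that
\begin{equation}\label{eq:JJ}
J-J'=\frac{\kappa-\kappa'}{\sqrt E+\sqrt{E'}}+h\Big(\frac1{\sqrt E+\sqrt{E'}}-\frac1{\sqrt D+\sqrt{D'}}\Big).
\end{equation}
The second term is $\pq|h|\theta^2/\delta^3\ll\rho\theta^2/\delta\ll1/T$.
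\end{proof}

\subsection{The hybrid bound}

We count the pairs $x,x'$ with a given $h$ by Lemma~\ref{lm:pairs}. We may enlarge $L$ to $\bd L$ for this purpose. The local factors of $\bd R$ and $\bd X$ are then $L_v\delta$ and $L_v\theta$. That of $\bd\Pi$ is $L_v^2Y\delta/T$ in types I and II, and $L_v^2\theta^2$ in type III. The hypothesis $y\pq\bd M$ holds by \eqref{eq:heights}, unless $G=0$. So the number of contributing pairs is
\[
\pq\prod_v\big(P_v+\mathbf 1_{\mathrm{II}}\,L_v^4\delta^3Y/T\big),\qquad
P_v=\begin{cases}L_v\mu+L_v^3\delta\mu\theta&\text{in types I and II},\\ L_v^4\theta^2&\text{in type III}.\end{cases}
\]
Here we used $L_v\delta\ll T\theta$ and $L_v\theta\gg1$ to absorb smaller terms.

Taking $h=0$ gives $\int\sum_D|G|^2dt\pq\bd\af\bd P$. There are $\pq L\bd\mu^2$ values $a\ne0$. So $\Sigma_0$ and the terms with $h=0$ contribute
\begin{equation}\label{eq:h0}
\pq\bd\af\bd P\,\big(L+\bd\rho^{-1}+L\bd\mu^2/\bd\rho\big).
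\end{equation}

Now let $h\ne0$ and $|h|_v\asymp A_v'\rho_v$, where $A'\ll A$. By the divisor bound there are $\pq L^2\bd A'\bd\rho$ pairs $(a,h)$. In type II we have $1+T\rho A'^3/\delta^5\ll Y\ll T\delta\rho$. Hence $A'Y^{-1/2}\pq A_0$, where $A_0=(\delta^5/(T\rho))^{1/3}$ in type II and $A_0=\mu^2$ otherwise. The terms with $h\ne0$ therefore contribute
\begin{equation}\label{eq:hne0}
\pq(L/\bd L)^2\prod_v\big(\af P\,L_v^2A_0+\mathfrak g\big),\qquad\mathfrak g=\mathbf 1_{\mathrm{II}}\,T^{-2}L_v^6\delta^4(T\delta\rho)^{1/2}.
\end{equation}

It remains to compare each local factor with $T^2\theta^3$. Put $L_0=(TH)^{1/2}$, $\beta=\delta H$ and $\Omega=TH^{-3/2}$. Then $T^2\theta^3\asymp L_0\theta\Omega$ and $T^{1/2}\ll L_0\ll\Omega$. The following table gives upper bounds, up to $Z^{O(1)}$.
\[
\begin{array}{l|c|cccc|c}
\text{type}&\af P/(L_0\theta)&L_v&\rho^{-1}&L_v\mu^2/\rho&L_v^2A_0&\mathfrak g/(T^2\theta^3)\\\hline
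\text{I}&(T\delta)^{-1}+H\theta&L_0&T\delta&T\delta&T^{1/2}&0\\
\text{II},\ \beta\le1&\beta&L_0&T^{1/2}/\beta&\beta\Omega&\beta^{4/3}T^{5/6}H^{-2/3}&\beta^5\\
\text{II},\ \beta\ge1&\beta^{-2}&L_0/\beta&T^{1/2}&\beta\Omega&\beta^{-1/3}T^{5/6}H^{-2/3}&\beta^{-3/2}\\
\text{III}&T^{1/2}H^{-7/2}&(T/H)^{1/2}&T^{1/2}&TH^{-1/2}&T/H&0
\end{array}
\]
We need the product of the first entry in a row with each of the next four to be $\pq\Omega$. For $T^{1/5}\ll H\ll T^{1/4}$ this holds with one exception. In type II, the column $L_v^2A_0$ gives
\begin{equation}\label{eq:exc}
\Omega\cdot H^{5/6}T^{-1/6}\min(\beta,1/\beta)^{7/3}.
\end{equation}
For $\alpha=\frac15$ this too is $\ll\Omega$. This proves the first case of Proposition~\ref{pr:ms}, and with it Theorem~\ref{th:1}.

\section{The mean square II}\label{sec:ms2}

Now let $\alpha=\frac14$, and suppose that $T_v\le Z$ at all but one place. We call the remaining place \emph{active}, and undecorated symbols refer to it. The other place has type 0 and affects our estimates only by factors $Z^{O(1)}$. We have $T\asymp H^4$, $\theta\asymp H^{-3/2}$ and $y\pq H^{3/4}$. Our goal is the bound $T^2\theta^3\asymp H^{7/2}$.

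By \eqref{eq:h0}--\eqref{eq:exc}, we may assume that the active place has type II, that $L\ge H^{-1/12}\bd L$, and that $H^{-1/14}\le\beta\le H^{1/14}$. Put $R=L\delta$, $X=L\theta$ and $\Pi_0=L^2\delta/T$. Then
\begin{equation}\label{eq:ranges}
H^{4/3}\pq R\pq H^{3/2},\qquad H^{5/6}\pq X\pq H,\qquad\Pi_0\pq1,\qquad\Pi_0y^2\pq R .
\end{equation}
In the expansion of $\sum_a\Sc_a$, insert a smooth cutoff to $|Y_1|\ll Z^C$, where $Y_1=\tau(J-J')$. This splits the sum into a low and a high frequency part.

\subsection{Low frequencies}

\begin{lemma}
The low frequency part is $\pq\af P\,L(1+\delta^2/\rho)$. In particular it is $\pq H^{7/2}$, by the table.
\end{lemma}

\begin{proof}
Write the cutoff as a Fourier integral. This replaces $1/t$ in \eqref{eq:kcirc} by an independent variable $s$ with $|s|\ll1$, at a cost $\pq1$. So we may replace $G(t,D)$ in $\Sc_a$ by a function $G^\flat(s,D)$ that does not depend on the active component of $t$, and integrate over $s$. As before, $\int\sum_D|G^\flat|^2ds\pq\af P$.

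Fix $s$ and $D_0$, and put $b_D=W((D-D_0)/(A\rho))G^\flat(s,D)$. Write $\sum_Db_D\overline{b_{D-h}}$ as a Fourier coefficient of $|\widehat b(\xi)|^2$, and apply Poisson summation in $h\in2a\Oc_1$. This bounds the low frequency part by $L\,\mathcal D\,\af P$, up to $Z^{O(1)}$, where
\[
\mathcal D=\sup_{\xi,D_0}\int\#\big\{(a,k)\in\Oc_1\times\Oc_{-1}:\ |a|\asymp A,\ |2a(\xi+\Xi_a(t,D_0))-k|\pq1/\rho\big\}\,dt .
\]
At the inactive place the conditions are $|a|\ll1$ and $|2a\xi-k|\pq1$.

Put $Y_0=T\rho A^3/\delta^5$. By \eqref{eq:Xi}, each pair $(a,k)$ is counted for a set of $t$ of measure $\pq(1+Y_0)^{-1}$. All the pairs lie in a symmetric convex body of area
\[
\pq A\,(TA^2/\delta^3+1/\rho)\ll(1+Y_0)\,\delta^2/\rho ,
\]
and the lattice has covolume $1$. If they span the plane, it follows that $\mathcal D\pq\delta^2/\rho$.

Otherwise $k/a$ is constant. For each $t$, the values $\Xi_a$ then lie in a ball of radius $\pq1/(A\rho)$. Since $|\partial_a\Xi_a|\asymp T/\delta^3$ and $LA\sq1$, the number of $a$ is
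\[
\pq1+L\delta^3/(TA\rho)\pq1+\Pi_0\delta^2/\rho .
\]
In both cases $\mathcal D\pq1+\delta^2/\rho$.
\end{proof}

\subsection{High frequencies}

By Lemma~\ref{lm:corr}, only terms with $h\ne0$ remain. We now undo the rescaling. After multiplying by a unit of $\Oc$, we may assume that $x$ lies in a box of size $\pq(R,X)$ at the active place, and has size $\pq1$ at the other. Primitive vectors are normalised to have size $\asymp1$ at the inactive place.

Decompose smoothly into classes with $|u_0|\asymp U$ and $|w_0|\asymp V$. Replacing $x'$ by $-x'$ interchanges $u$ and $w$, so we may assume $V\le U$. Put $\Pi=UV=\Pi_0Y$. By \eqref{eq:JJ}, $|Y_1|\asymp Y$. Lemma~\ref{lm:corr} then shows that $Z^C\ll Y\pq T\delta\rho$, and that each pair has weight $\pq\af Y^{-1/2}$. Finally, fix the dyadic size $R'$ of $\max(|w_P|,\Pi/R)$.

Suppose we can bound the number of pairs in a class, for each $h$, by
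\begin{equation}\label{eq:goal}
\pq R^2(Y+X^{1/2}).
\end{equation}
There are $\pq L^2\delta^2\rho$ pairs $(a,h)$, so the class then contributes
\[
\pq\af R^4\big((T\delta\rho)^{1/2}+X^{1/2}\big)\pq H^{7/2}.
\]
For the last step we used $\af\asymp H^{-3}/\beta$, $R\pq H^{3/2}\min(\beta,1)$ and $T\delta\rho\ll H\beta$.

Let $\ell^*$ be the first minimum of the box dual to $\Bc(R',V)$. Call the class \emph{resonant} if $R'>R/X^{1/2}$ and $\ell^*<Z^{-C}\Pi_0$. The next two lemmas complete the proof of Proposition~\ref{pr:ms}, and hence of Theorem~\ref{th:2}.

\begin{lemma}
The sum over a resonant class becomes negligible after adding, for each $h$, a set of pairs whose size satisfies \eqref{eq:goal}.
\end{lemma}

\begin{proof}
There is a primitive $\cf$ with $|\cf_0|\pq\ell^*/V$ and $|\cf_P|\pq\ell^*/R'$. By the product formula, every $w$ in the class is orthogonal to $\cf$. By \eqref{eq:ranges}, $|\cf_P|\pq H^{-5/6}$, which is much smaller than $1/y$. So $\cf$ is not isotropic, by \eqref{eq:heights}, and it follows that $|\cf_0|\sq1$.

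We first drop the conditions $x,x'\notin\nf^\perp$. By \eqref{eq:upper}, there are $\pq RXy\pq R^2X^{1/2}$ elements of $\nf^\perp$ in the box. Given $h$ and one of $x,x'$, the other has prescribed norm and prescribed pairing with $\cf$. Its projection to $\cf^\perp$ then represents a given number, of size $\asymp R^2$, by a non-degenerate binary form. This leaves $\pq1$ choices. So the added pairs satisfy \eqref{eq:goal}.

Now fix $a$, $t$ and $D_0-D$, and sum over the shifts $(x+j\cf,x'+j\cf)$ with $j\in\Oc$. These preserve $w$ and $h$, and $|j|\ll U/|\cf_0|$. Along a shift, $D$ and $E$ change by $\pq X^2$, that is, by a proportion $\pq\theta^2/\delta^2$. Both $h\,\Xi_a$ and $Y_1$ are $\pq T\delta\rho$, and $T\delta\rho\cdot\theta^2/\delta^2\ll1$ by \eqref{eq:rho}. In view of \eqref{eq:JJ}, the summand is thus a flat function of $j$ times $\psi(\xi j)$, where
\[
|\xi|\asymp Y|\cf_0|/U=|\cf_0|V/\Pi_0\pq Z^{-C}.
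\]
Apply Poisson summation. Only frequencies that lie within $Z^{O(1)}|\xi|/Y$ of $\xi$ at the active place, and have size $\pq1$ at the other, can contribute. Zero is excluded because $Y$ is large. Every other element of $\Oc$ is excluded by the product formula.
\end{proof}

\begin{lemma}
A non-resonant class satisfies \eqref{eq:goal}.
\end{lemma}

\begin{proof}
Write $w=lw'$ with $w'$ primitive. As $l$ divides $2h\ne0$, we may fix $l$. By Lemma~\ref{lm:lines}(b), each $w$ has $\pq1+K+RU|l|/R'$ partners $u$, where $1/K$ is the first minimum of $w^\perp\cap\Bc(R,U)$. We sum the three terms over $w'$. We freely use \eqref{eq:ranges} and $V\le\Pi^{1/2}\pq Y^{1/2}$.

\emph{The first term.} By Lemma~\ref{lm:lines}(a), it gives $\pq R^2(1+V)$.

\emph{The third term.} It gives $\pq RU(|l|+\mathcal V)/R'$, where $\mathcal V=R'^2V(1+1/\ell^*)$. By \eqref{eq:heights}, $|l|\pq R'y+V$, and this contributes $\pq RXy+R^2$. If $R'\le R/X^{1/2}$, we use $\mathcal V\pq R'(R'V+R'+Vy)$ and obtain $R^2\Pi+R^2X^{1/2}+Ry\Pi$. Otherwise $\mathcal V\pq R'^2V/\Pi_0$ by non-resonance, and we obtain $R^2Y$. All of these are acceptable.

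\emph{The second term.} It is dominated by the other two unless $K\ge Z^C(1+U)$. In that case $w$ is orthogonal to a primitive $u'\in K^{-1}\Bc(R,U)$.

Suppose that $u'\notin\Q\nf$. Then $|u'_P|\asymp\Upsilon$ with $1\pq\Upsilon\pq R/K$. By Lemma~\ref{lm:lines}, there are $\pq\Upsilon^2+y\Upsilon U/K$ such vectors, and each is orthogonal to $\pq1+RV/\Upsilon$ vectors $w'$. Multiplying by $K$, we get $\pq R^2(1+V)+RXy+Ry\Pi$, which is acceptable.

Finally suppose that $u'\in\Q\nf$, so that $w\in\nf^\perp$. If $|\nf_0|\asymp|\nf|$, as is always the case at the real place, then $K\pq Uy$ and there are $\pq1+RVy$ vectors $w'$. This gives $Uy+R\Pi y^2\pq R^2Y$.

Otherwise the active place is $p$, and we may assume $|\nf_0|,|\nf_2|<|\nf_1|$. Then $w\perp\nf$ gives $|w_2|<\max(|w_0|,|w_1|)$. If $|w_1|>|w_0|$, then $E-E'=w_1x_2+x_1'w_2$ has size $\asymp R|w_1|$. Since $|E-E'|\le|h|+\Pi\pq R^2\rho\pq R$, we have $|w_P|\pq1+V$ in any case. So there are $\pq1+(1+V)Vy$ vectors $w'$, while $K\pq Ry$. This gives $Ry^2(1+\Pi)\pq R^2(X^{1/2}+Y)$.
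\end{proof}

\end{document}
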